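\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tail}[2]{\|#1\|_{\setminus #2}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}

\title{The Price of Ignoring Coordinates:\\
Tight Trade-offs for Robust Approximate Nearest Neighbor Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In robust nearest neighbor search, the distance between two points is
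their $L_p$ distance after discarding the $k$ coordinates in which they
differ most. Har-Peled and Mahabadi gave a data structure that discards
$O(k)$ coordinates and loses a constant factor in the distance. We show
that, for every fixed $p\ge1$ and $\eps>0$, one can discard only
$\lceil(1+\eps)k\rceil$ coordinates and lose only a factor $1+\eps$, with
query time sublinear and space almost linear in the number of points.

More generally, we characterize the time--space trade-off for every $p$ and
every pair of approximation factors, up to an arbitrarily small change in
these factors. The matching lower bound holds for data-dependent search
trees. For $L_1$, the trade-off is exactly that of ordinary approximate
search, so robustness is free. For $1<p\le2$ it is not free. As a
by-product, we get $(1+\eps)$-approximate nearest neighbor search in $L_p$,
for every fixed $p>2$, with sublinear query time and almost linear space.
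\end{abstract}

\section{Introduction}

In the \emph{approximate nearest neighbor} (ANN) problem, one stores a set
$P$ of $n$ points in $\R^d$, so that a point of $P$ that is almost closest
to a query $q$ can be found quickly. When closeness is measured by a norm,
one faulty coordinate suffices to hide the right answer. Har-Peled and
Mahabadi \cite{HM17} therefore proposed to measure it by $\tail{x-q}{k}$,
the $L_p$ norm of $x-q$ after its $k$ entries of largest absolute value are
set to zero. Let $r=\min_{x\in P}\tail{x-q}{k}$. We call $x\in P$ an
\emph{$(\alpha,\beta)$-approximate} answer if
\[
  \tail{x-q}{\lceil\alpha k\rceil}\le\beta r .
\]
Both relaxations are needed. The case $\alpha=1$ contains exact search in
Hamming space (scale the cube up), and so does the case $\beta=1$ (repeat
each coordinate many times). Under the strong exponential time hypothesis,
this rules out polynomial preprocessing with query time $n^{1-\Omega(1)}$
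\cite{Rub18}.

The main theorem of \cite{HM17} uses $O(n^\delta\log n)$ ordinary
$c^{1/p}$-ANN structures, and achieves $\alpha=O(c+1/\delta)$ and
$\beta=O((c+1/\delta)^{1/p})$. For $L_1$, that paper also achieves
$\beta=1+\eps$, but then $\alpha$ grows polynomially in $1/\eps$. This
leaves two questions. Can $\alpha$ and $\beta$ both be close to $1$? And
what are the right exponents of $n$?

\subsection{Results}

Throughout, $p\ge1$ and $\alpha,\beta>1$ are constants, $k$ and $d$ are
arbitrary, and $\tO$ hides factors polynomial in $\log(nd)$. We say that
\emph{exponents $(\rho_q,\rho_u)$ are achieved} if, for every fixed
$\gamma>0$, there is a data structure with query time
$\tO(dn^{\rho_q+\gamma})$, and with space and preprocessing time
$\tO(dn^{1+\rho_u+\gamma})$. These bounds are for the version in which an
upper bound $r$ is given in advance. Appendix~\ref{app:radius} removes this
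assumption, at the cost of a factor $\tO(d)$ in space and preprocessing.

\begin{enumerate}[label=(\Alph*)]
\item \textsc{The trade-off.} We define a set of exponents
$\Reg_p(\alpha,\beta)$ by two information inequalities about a single
coordinate. Every pair in this set is achieved, for any approximation
factors $\alpha'>\alpha$ and $\beta'>\beta$ (Theorem~\ref{thm:main}). No
pair outside it is achieved by a \emph{tree scheme} with factors
$\alpha,\beta$ (Theorem~\ref{thm:lower}). This model allows data-dependent
trees, and it includes our data structure.

\item \textsc{All approximation factors.} For every $p$ and
$\alpha=\beta=1+\eps$, we achieve $\rho_u=0$ with $\rho_q<1$, and also
$\rho_q=0$ with $\rho_u<\infty$ (Corollary~\ref{cor:eps}).

\item \textsc{Robustness is free in $L_1$.} For $p=1$ and
$c=\min(\alpha,\beta)$, we achieve all exponents with
\begin{equation}\label{eq:curve}
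  c\sqrt{\rho_q}+(c-1)\sqrt{\rho_u}\ge\sqrt{2c-1},
\end{equation}
for example $\rho_q=\rho_u=1/(2c-1)$. This is optimal for tree schemes, and
it equals the trade-off for ordinary $c$-ANN \cite{ALRW17}. Thus,
discarding $2k$ coordinates and doubling the distance takes query time
about $n^{1/3}$ and space about $n^{4/3}$.

\item \textsc{Robustness is not free in $L_2$.} For $1<p\le2$, ordinary
$\beta$-ANN achieves \eqref{eq:curve} with $c=\beta^p$. For robust search
with $\alpha=\beta^p=c$, tree schemes are strictly worse, for every $c>1$.
In $L_2$, as $c$ grows, the optimal balanced exponent is between $1.1-o(1)$
and $1.59$ times the ordinary one (Theorem~\ref{thm:explicit}).

\item \textsc{Ordinary ANN for $p>2$.} The bounds in (B) also hold for
ordinary $(1+\eps)$-ANN in $L_p$, for every fixed $p$
(Corollary~\ref{cor:eps}).
\end{enumerate}
For $p>1$ we bound $\Reg_p$ explicitly, but have no closed form for it. The
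constants hidden in our bounds are very large.

\subsection{Related Work}

We know of no previous improvement of the bounds of \cite{HM17}. For
ordinary ANN with $p\le2$, Andoni and Razenshteyn \cite{AR15} obtained the
balanced exponent, and Andoni, Laarhoven, Razenshteyn and Waingarten
\cite{ALRW17} obtained the curve \eqref{eq:curve}. The latter proved it
optimal for data-independent \emph{list-of-points} structures, and
conjectured that this extends to data-dependent ones. The balanced case of
such an extension is in \cite{AR16}, for hash functions of bounded
description length. Our lower bound uses a similar restriction, and covers
the whole curve.

Dubiner \cite{Dub10} characterized the cost of bucketing for
\emph{random} strings by information inequalities, which are a form of
hypercontractivity \cite{AG76,Nai14}. Ahle and Knudsen \cite{AK20}
developed related filters for set similarity. Our set $\Reg_p$ is of the
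same kind. The new point is that its exponents can be achieved on
worst-case inputs with real coordinates.

\paragraph{ANN for $p>2$.}
Almost linear space was known with approximation $O(p)$; see \cite{KNT21}.
Bao et al.\ \cite{BBM24} get polynomial space and query time about
$n^\gamma$, for any approximation above a universal constant. Query time
polynomial in $d\log n$ is studied in \cite{BG19,KPS25,KP26}. These papers
optimize the dependence on $p$, which we do not. We are not aware of an
earlier result like (E).

\subsection{Techniques}

As in \cite{HM17}, we cap the contribution of each coordinate. One cap
loses constant factors, but all caps together describe the robust distance
exactly. The task is then to satisfy several constraints at once, each a
sum over the coordinates.

\paragraph{From points to strings.}
We first confine the search to a ball whose radius is a large constant
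times $r$. For this we iterate a capped Mazur map, following
\cite{BG19,KPS25}. Inside the ball, a small additive error is harmless. We
show that the ball then embeds into strings of length $O(\log n)$ over a
fixed finite set of reals, preserving all the capped distances. This step
uses level sets with random boundaries \cite{IW05} and min-wise sampling
\cite{Bro97}. Centering and min-wise sampling also appear in \cite{BBM24},
and additive dimension reduction for incompressible subsets of $L_p$ is
studied in \cite{Esk21}.

\paragraph{From worst-case strings to random strings.}
Following \cite{AR15,ALRW17}, we alternate between removing dense clusters
and applying random filters. Their clusters are enclosed in smaller
spheres. Ours refine a partition of the \emph{coordinates}, and an energy
argument, as in weak regularity \cite{FK99}, bounds the number of
refinements. Outside the clusters, the data behaves like random strings
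whose distribution depends only on the class of the coordinate. The data
structure prepares the best filter for every such distribution.

\section{Preliminaries}

\subsection{The problem}

We work in the real RAM, with rounding and elementary functions. Fix an
integer $k\ge1$ and a radius $r>0$. A point $x$ is \emph{near} $q$ if
$\tail{x-q}{k}\le r$. It is \emph{$(\alpha,\beta)$-acceptable} if
$\tail{x-q}{\lceil\alpha k\rceil}\le\beta r$. If $P$ contains a near point,
the data structure must report an acceptable one.

For $\theta\ge0$, $t\in\R$ and $z\in\R^d$, let
\[
  f_\theta(t)=\min(|t|^p,\theta)
  \qquad\text{and}\qquad
  F_\theta(z)=\sum\nolimits_i f_\theta(z_i).
\]
Observe that $f_\theta$ is nondecreasing in $\theta$, that
$f_\theta/\theta$ is nonincreasing in $\theta$, and that
\begin{equation}\label{eq:triangle}
  f_1(s+t)\le2^{p-1}\bigl(f_1(s)+f_1(t)\bigr).
\end{equation}

\begin{lemma}\label{lem:dual}
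For every integer $j\ge0$, we have
$\tail{z}{j}^p=\max_{\theta\ge0}\,(F_\theta(z)-j\theta)$.
\end{lemma}
\begin{proof}
The $j$ largest entries contribute at most $j\theta$ to $F_\theta(z)$, and
the others contribute at most $\tail{z}{j}^p$. Both bounds are tight when
$\theta$ is the $(j+1)$th largest value of $|z_i|^p$. If $j\ge d$, take
$\theta=0$.
\end{proof}

We scale the input so that $r^p=k$. By Lemma~\ref{lem:dual},
\begin{align}
 x\text{ is near }q
   &\iff F_\theta(x-q)\le k(1+\theta)\ \text{ for all }\theta>0,
   \label{eq:near}\\
 x\text{ is $(\alpha,\beta)$-acceptable}
   &\impliedby F_\theta(x-q)\le k(\beta^p+\alpha\theta)\ \text{ for all }\theta>0.
   \label{eq:accept}
\end{align}

\subsection{Sources and their exponents}

A \emph{source} is a triple $(W,X,Y)$ of random variables with finitely
many values. It models one coordinate: $W$ is its \emph{class}, $X$ is its
value in the near point, and $Y$ is its value in the query. We write $X'$
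for a copy of $X$ that is drawn given $W$, independently of $(X,Y)$. It
models an unrelated data point.

\begin{defn}\label{def:hard}
A source with real $X,Y$ is \emph{$(\alpha,\beta)$-hard} if there are
$a,b>0$ such that
\[
 \E f_\theta(X-Y)\le a+b\theta\ \text{ for all }\theta>0,
 \quad\text{and}\quad
 \E f_\theta(X'-Y)>\beta^pa+\alpha b\theta\ \text{ for some }\theta>0 .
\]
\end{defn}

Scaling $X$ and $Y$ preserves hardness. We may use this to make $a=b$, or
to make the second inequality hold at $\theta=1$.

For a further random variable $U$ with finitely many values, write
$I_X=I(U;X\mid W)$, $I_Y=I(U;Y\mid W)$ and $I_{XY}=I(U;X,Y\mid W)$, with
natural logarithms.

\begin{defn}
A source \emph{admits} $(\rho_q,\rho_u)\in[0,\infty)^2$ if, for every
$\gamma>0$, there is a variable $U$, jointly distributed with the source,
such that
\begin{equation}\label{eq:admit}
  I_{XY}-I_Y<(\rho_q+\gamma)I_X
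  \qquad\text{and}\qquad
  I_{XY}-I_X<(\rho_u+\gamma)I_X .
\end{equation}
The set $\Reg_p(\alpha,\beta)$ consists of the pairs admitted by every
$(\alpha,\beta)$-hard source.
\end{defn}

Informally, $U$ describes a filter. The quantity $I_X$ measures how much it
shrinks the data set, and the two differences measure how often the query
and the data points must be copied.

\section{Searching among short strings}\label{sec:strings}

Fix a finite alphabet $\Sigma$, cost functions
$g_1,\ldots,g_J:\Sigma^2\to[0,\infty)$, thresholds $a_j,b_j$, and a slack
$\zeta>0$. For $x,q\in\Sigma^m$, let $g_j(x,q)=\frac1m\sum_ig_j(x_i,q_i)$.
The string $x$ is \emph{close} to $q$ if $g_j(x,q)\le a_j$ for all $j$. It
is \emph{tolerable} if $g_j(x,q)\le b_j+\zeta$ for all $j$. A source with
$X,Y\in\Sigma$ is \emph{critical} if $\E g_j(X,Y)\le a_j$ for all $j$, and
$\E g_j(X',Y)\ge b_j$ for some $j$.

In this section we assume that every critical source admits
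$(\rho_q,\rho_u)$, and we fix $\gamma>0$. We describe $U$ by its
\emph{channel} $K(u\mid w,a,b)=\Pr[U=u\mid W=w,X=a,Y=b]$. We first need
channels whose quality does not depend on the number of classes.

\begin{lemma}\label{lem:uniform}
There are constants $M\ge2$ and $0<\kappa\le\ln M$ such that every critical
source has a channel that satisfies \eqref{eq:admit}, $I_X\ge\kappa$, and
$K(u\mid w,a,b)\le M\,K(u\mid w,a',b')$ for all $u,w,a,b,a',b'$.
\end{lemma}
\begin{proof}
First consider sources with at most $h=2|\Sigma|^2$ classes. The laws of
$(X,Y)$ and $(X',Y)$ depend continuously on the source, so the critical
ones form a compact set. Each has a channel satisfying \eqref{eq:admit},
and in particular $I_X>0$. The inequalities are strict and continuous, so
we may perturb the channel to have positive entries. It then works on a
neighborhood of the source, with $I_X$ bounded away from zero. A finite
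subcover gives a finite list of channels, and the constants $M,\kappa$.

For a general critical source, keep the laws of $(X,Y)$ given $W$ fixed.
Consider all laws of $W$ that give the same law of $(X,Y)$ and the same law
of $(X',Y)$. They form a polytope defined by nonnegativity and $h$ linear
equations, so each vertex has at most $h$ nonzero entries. Write the actual
law of $W$ as a mixture of vertices, and let $V$ be the index of the
vertex. We generate $V$ from $W$ alone. Given $V$, the source is critical
and has at most $h$ classes, so we can generate $U'$ by a channel from the
list. Set $U=(V,U')$. Since $V$ is independent of $(X,Y)$ given $W$, each
of $I_X,I_Y,I_{XY}$ is the average over $V$ of the corresponding quantity
for $U'$. The factor $\Pr[V=v\mid W=w]$ cancels in the ratio bound.
\end{proof}

The finite list is built into the algorithm. The channel of a source with
$O(1)$ classes can then be computed in constant time.

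\subsection{The preprocessing and query algorithms}

\paragraph{Input.}
The input is a list $P$ of at most $n$ strings of length $m=O(\log n)$,
where $n$ is sufficiently large. Choose $\eta\in(0,\kappa/6]$ so small that
\begin{equation}\label{eq:eta}
 (\rho+\gamma)I+2\eta\le(\rho+2\gamma)(I-3\eta)
 \qquad\text{for all } I\ge\kappa\text{ and }\rho\in\{\rho_q,\rho_u\}.
\end{equation}
Let $M'$ be the maximum of $M$ and all values of the $g_j$. Choose $\eps>0$
with $M'\sqrt{2\eps|\Sigma|}\le\min(\eta,\zeta)$, and set
\[
 \ell=\Bigl\lceil\frac{\gamma\ln n}{(\eps^{-2}+2)\ln M}\Bigr\rceil,\qquad
 \tau=M^{-\ell},\qquad
 s=\lceil3\tau^{-1}\ln n\rceil,\qquad
 C_0=1+J/\eps .
\]

\paragraph{Labelings.}
A \emph{labeling} $w$ assigns a class $w_i$ to each position $i\in[m]$. The
\emph{type} of a tuple of strings, such as $(w,x,q)$, is the law of
$(w_i,x_i,q_i)$ for a uniform position $i$.

For functions on $[m]\times\Sigma$, let
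$\ip{u}{v}=\frac1m\sum_{i,a}u(i,a)v(i,a)$. Encode a string $x$ by the unit
vector $e_x(i,a)=\ind{x_i=a}$. Let $\Pi_w$ be the orthogonal projection
that averages over the positions of each class, and let
$\psi_w(x)=e_x-\Pi_we_x$. Then $\|\psi_w(x)\|\le1$. If $(W,X)$ is
distributed as the type of $(w,x)$, then for every $v$,
\begin{equation}\label{eq:psi}
 \ip{\psi_w(x)}{v}
 =\E_i\,v(i,x_i)-\E_i\sum\nolimits_a\Pr[X=a\mid W=w_i]\,v(i,a).
\end{equation}

\paragraph{Filters.}
Consider a critical type $\pi$ of a triple $(w,x,y)$, with its channel $K$
from Lemma~\ref{lem:uniform}. Let $K_0$, $K_X$ and $K_Y$ be the laws of $U$
given $W$, given $(W,X)$, and given $(W,Y)$. When conditioning on an event
of probability zero, use $K_0$. All these laws are within a factor $M$ of
each other, so $I_X,I_{XY}\le\ln M$.

A \emph{$\pi$-filter} consists of $\ell$ independent pairs $(i_t,u_t)$,
where $i_t$ is uniform in $[m]$ and $u_t\sim K_0(\cdot\mid w_{i_t})$. Define
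\[
 \Lambda_X(x)=\prod_{t=1}^{\ell}
   \frac{K_X(u_t\mid w_{i_t},x_{i_t})}{K_0(u_t\mid w_{i_t})},
\]
and define $\Lambda_Y(q)$ and $\Lambda_{XY}(x,q)$ in the same way from
$K_Y$ and $K$. Each has expectation $1$, for any fixed strings. A data
string $x$ \emph{passes} if $\Lambda_X(x)\ge e^{\ell(I_X-\eta)}$. A query
$q$ \emph{passes} if $\Lambda_Y(q)\ge e^{\ell(I_Y-\eta)}$.

\paragraph{Preprocessing.}
We build a tree. A node is a triple $(S_0,w,N)$, where $S_0\subseteq P$ and
$1\le|S_0|\le N$. The root has $S_0=P$, a single class, and $N=n$. A child
is created only if it satisfies this size condition. At a node, split $S_0$
according to the type of $(w,x)$, and process each part $S$ as follows.
\begin{enumerate}[label=(\roman*)]
\item Store $s$ independent uniform samples from $S$.
\item Assign each $x\in S$ to the first sample $z$ with
$\ip{\psi_w(x)}{\psi_w(z)}\ge\eps$, if there is one. The set $S_z$ assigned
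to $z$ gives a \emph{cluster child} $(S_z,(w,z),N)$, in which position $i$
has class $(w_i,z_i)$. Let $R$ be the set of unassigned strings.
\item If $|R|\le C_0\tau N$, create the child $(R,w,C_0\tau N)$.
\item Otherwise, for every critical type $\pi$ of a triple $(w,x,y)$ with
$x\in S$ and $y\in\Sigma^m$, draw
$\lceil2e^{\ell(I_{XY}+\eta)}\ln n\rceil$ independent $\pi$-filters. Each
gives a \emph{filter child} $(R',w,Ne^{-\ell(I_X-3\eta)})$, where $R'$ is
the set of strings of $R$ that pass it.
\end{enumerate}

\paragraph{Query.}
At a node, check all the stored samples, and report one if it is tolerable.
Otherwise recurse into all children, except for the filter children whose
filter $q$ does not pass.

\subsection{Analysis}

\subsubsection{The size of the tree}

\begin{lemma}\label{lem:depth}
Every path contains at most $\eps^{-2}$ cluster children, and the tree has
depth $O(1)$.
\end{lemma}
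\begin{proof}
Let $x\in S_z$ and $w'=(w,z)$. The vector $\psi_w(z)$ has norm at most $1$
and lies in the range of $\Pi_{w'}$. Hence
$\|\Pi_{w'}\psi_w(x)\|\ge\eps$. Since
$\psi_{w'}(x)=\psi_w(x)-\Pi_{w'}\psi_w(x)$, we get
$\|\psi_{w'}(x)\|^2\le\|\psi_w(x)\|^2-\eps^2$. This can happen at most
$\eps^{-2}$ times to a string of the last node of the path. Every other
step divides $N$ by at least $e^{\ell\kappa/2}=n^{\Omega(1)}$, and $N\ge1$
at all nodes.
\end{proof}

In particular, every labeling has $O(1)$ classes. So there are only
$m^{O(1)}=\tO(1)$ types at a node.

\begin{lemma}\label{lem:cost}
The expected time of any query is $\tO(n^{\rho_q+3\gamma})$. The expected
space and preprocessing time are $\tO(|P|\,n^{\rho_u+3\gamma})$.
\end{lemma}
\begin{proof}
Fix a type $\pi$, and let $N'$ be the parameter of its filter children. By
Markov's inequality, \eqref{eq:admit} and \eqref{eq:eta}, the expected
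number of $\pi$-filters that a query passes is at most
\[
  3e^{\ell(I_{XY}-I_Y+2\eta)}\ln n\le3(N/N')^{\rho_q+2\gamma}\ln n .
\]
Suppose that the paths below a node have at most $h$ steps, of which at
most $j$ are cluster steps. By induction on $h$, a query visits at most
$A^hs^jN^{\rho_q+2\gamma}$ nodes of its subtree in expectation, for a
suitable $A=\tO(1)$. Indeed, each of the $\tO(1)$ parts has at most $s$
cluster children, for which $j$ drops by one. It has at most one child of
kind (iii), and $\tO(1)$ types, to which the displayed bound applies.

The same induction shows that a data string lies in
$\tO(n^{\rho_u+2\gamma})$ nodes in expectation. Here we use
$I_{XY}-I_X$, and there is no factor $s^j$ because the clusters are
disjoint. A node costs $\tO(M^{2\ell})$ time and space for each string or
query that reaches it. Finally, $s^{1/\eps^2}M^{2\ell}=\tO(n^\gamma)$.
\end{proof}

\subsubsection{Finding a tolerable string}

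\begin{lemma}\label{lem:few}
Suppose that, for each $x\in R$, fewer than $\tau N$ strings $x'\in S$ have
$\ip{\psi_w(x)}{\psi_w(x')}\ge\eps$. Then, for any
$v:[m]\times\Sigma\to[0,M']$, at most $\tau N/\eps$ strings $x\in R$ have
$\ip{\psi_w(x)}{v}>\min(\eta,\zeta)$.
\end{lemma}
\begin{proof}
Let $E$ be the set of these strings. Since $\|v\|\le M'\sqrt{|\Sigma|}$,
the choice of $\eps$ gives
\[
  2\eps|E|^2\le\Bigl\|\sum\nolimits_{x\in E}\psi_w(x)\Bigr\|^2
  \le\eps|E|^2+\tau N|E|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:step}
Let $x^*$ be close to $q$, and consider a node containing $x^*$. With
probability $1-O(1/n)$, either the node stores a tolerable sample, or the
query recurses into a child containing $x^*$.
\end{lemma}
\begin{proof}
Let $S$ be the part containing $x^*$. The samples miss a fixed subset of
$S$ of size at least $\tau N$ with probability at most $n^{-3}$. Apply this
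to the set of tolerable strings, and to the set
$\{x'\in S:\ip{\psi_w(x)}{\psi_w(x')}\ge\eps\}$ for each $x\in S$. We may
thus assume that $S$ has fewer than $\tau N$ tolerable strings, and that
the hypothesis of Lemma~\ref{lem:few} holds. We may also assume that
$x^*\in R$ and $|R|>C_0\tau N$, as otherwise we are done. Let
$\pi=(W,X,Y)$ be the type of $(w,x^*,q)$.

We first show that $\pi$ is critical. Let $v_j(i,a)=g_j(a,q_i)$. By
Lemma~\ref{lem:few} and the choice of $C_0$, some $x\in R$ is not tolerable
and has $\ip{\psi_w(x)}{v_j}\le\zeta$ for all $j$. The pairs $(w,x)$ and
$(w,x^*)$ have the same type. So \eqref{eq:psi} gives
$\ip{\psi_w(x)}{v_j}=g_j(x,q)-\E g_j(X',Y)$, and hence
$\E g_j(X',Y)\ge b_j$ for some $j$. Also $\E g_j(X,Y)=g_j(x^*,q)\le a_j$
for all $j$.

Call a $\pi$-filter \emph{good} if $x^*$ and $q$ pass it, if
$|R'|\le Ne^{-\ell(I_X-3\eta)}$, and if
$\Lambda_{XY}(x^*,q)\le e^{\ell(I_{XY}+\eta)}$. Consider the \emph{planted}
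distribution of filters, in which
$u_t\sim K(\cdot\mid w_{i_t},x^*_{i_t},q_{i_t})$. Its density with respect
to the true distribution is $\Lambda_{XY}(x^*,q)$. We claim that a planted
filter is good with probability $1-o(1)$.

Under the planted distribution, the logarithms of $\Lambda_X(x^*)$,
$\Lambda_Y(q)$ and $\Lambda_{XY}(x^*,q)$ are sums of $\ell$ independent
terms bounded by $\ln M$. The terms have means $I_X$, $I_Y$ and $I_{XY}$,
respectively. So Chebyshev's inequality handles all conditions but the one
on $|R'|$. For that one, let
\[
 v(i,a)=\sum\nolimits_uK(u\mid w_i,x^*_i,q_i)\,
   \frac{K_X(u\mid w_i,a)}{K_0(u\mid w_i)}\in[0,M].
\]
For every $i$ we have $\sum_a\Pr[X=a\mid W=w_i]\,v(i,a)=1$. By
\eqref{eq:psi}, the planted expectation of $\Lambda_X(x)$, for $x\in R$, is
\[
  \bigl(\E_i\,v(i,x_i)\bigr)^\ell=\bigl(1+\ip{\psi_w(x)}{v}\bigr)^\ell .
\]
By Lemma~\ref{lem:few}, this is at most $e^{\ell\eta}$ for all but
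$\tau N/\eps\le Ne^{-\ell I_X}/\eps$ strings. By Markov's inequality, the
planted expectation of $|R'|$ is at most
$(1+1/\eps)Ne^{-\ell(I_X-2\eta)}$. A second use of Markov's inequality
proves the claim.

A true filter is therefore good with probability at least
$\frac12e^{-\ell(I_{XY}+\eta)}$. So one of the filters drawn for $\pi$ is
good, with probability at least $1-1/n$.
\end{proof}

\subsection{The result}

Applying Lemma~\ref{lem:step} along a path of constant length, and using
Lemma~\ref{lem:cost}, we get the following.

\begin{theorem}\label{thm:strings}
Suppose that every critical source admits $(\rho_q,\rho_u)$, and fix
$\gamma>0$. A list $P$ of at most $n$ strings of length $O(\log n)$ can be
preprocessed in expected time and space $\tO(|P|\,n^{\rho_u+3\gamma})$, so
that a query takes expected time $\tO(n^{\rho_q+3\gamma})$. If a string of
$P$ is close to the query, then a tolerable string is reported with
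probability $1-o(1)$.
\end{theorem}

\section{Robust search under the $L_p$ norm}

We may assume that $n$ exceeds a large constant and that
$\log_2d\le\sqrt n$. Otherwise a linear scan takes $\tO(d)$ time.

\subsection{Confining the search to a ball}

Let $\Phi(t)=\int_0^tp\min(|u|,1)^{p-1}du$, and let
$D(s,t)=\min(|\Phi(s)-\Phi(t)|,1)$. This is the probability that a randomly
shifted unit grid separates $\Phi(s)$ from $\Phi(t)$. We have
\begin{equation}\label{eq:mazur}
 2^{1-p}f_1(s-t)\le D(s,t)\le
 p2^{p-1}f_1(s-t)^{1/p}\bigl(f_1(s)+f_1(t)\bigr)^{1-1/p}.
\end{equation}
For the lower bound, note that $\Phi$ increases by at least $2(u/2)^p$ on
any interval of length $u\le1$. The upper bound follows from the mean value
theorem if $|s-t|\le1$. Otherwise it follows from $\max(|s|,|t|)\ge1/2$.

\begin{lemma}\label{lem:local}
For every $\gamma\in(0,1/2]$ there is a constant $C$ with the following
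property. In expected time $\tO(dn)$ one can partition $P$ randomly into
cells, each with a center, so that a query is sent to at most one cell in
expected time $\tO(d)$. If $x^*\in P$ is near $q$, then with probability
$\Omega(n^{-\gamma})$ the query is sent to the cell of $x^*$, and its
center $z$ satisfies $F_1(y-z)\le Ck$ for $y=q$ and for all $y$ in the
cell.
\end{lemma}
\begin{proof}
Start with a single cell and $R=d/k$. The center of a cell is any of its
points. While $R$ exceeds a large constant $C'$, perform the following
round and then halve $R$. For each coordinate, draw a Poisson number of
independently shifted unit grids, with mean $\lambda=3\cdot2^p(\ln n)/(Rk)$.
In a cell with center $z$, the \emph{key} of a point $y$ lists the grid
intervals that contain the numbers $\Phi(y_i-z_i)$. Split each cell by key,
and store the keys in a balanced search tree. The expected length of a key
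is $O(d\log n)$, and there are at most $\log_2d$ rounds.

Two points $x,y$ get the same key with probability
$\exp(-\lambda\sum_iD(x_i-z_i,y_i-z_i))$. Suppose that $q$ is in the cell
of $x^*$, and that $F_1(y-z)\le Rk$ for all data points $y$ of this cell.
This holds initially. By \eqref{eq:mazur}, two points with $F_1(x-y)>Rk/2$
get the same key with probability at most $n^{-3}$.

By \eqref{eq:near} we have $F_1(x^*-q)\le2k$, and so $F_1(q-z)=O(Rk)$ by
\eqref{eq:triangle}. Now \eqref{eq:mazur} and H\"older's inequality give
$\sum_iD(x^*_i-z_i,q_i-z_i)=O(kR^{1-1/p})$. So $x^*$ and $q$ get the same
key with probability at least $n^{-\gamma_R}$, where
$\gamma_R=O(R^{-1/p})$. The $\gamma_R$ form a geometric series, and their
sum is at most $\gamma$ if $C'$ is large.

Thus the supposition survives the round with probability at least
$n^{-\gamma_R}-1/n\ge n^{-\gamma_R}(1-n^{-1/2})$. The product over the at
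most $\sqrt n$ rounds is $\Omega(n^{-\gamma})$. Take $C=2^{p-1}(C'+2)$.
\end{proof}

\subsection{Mapping the ball to a finite alphabet}

Fix a finite set $\Theta\subset[\theta_-,\theta_+]$, where
$0<\theta_-\le1\le\theta_+$.

\begin{lemma}\label{lem:coord}
For every $\xi>0$ there are a finite set $\Sigma\subset\R$ containing $0$,
constants $\sigma_0,C_1>0$, and a random map $G:\R\to\Sigma$, such that for
all $s,t\in\R$ and $\theta\in\Theta$,
\[
 \bigl|\E f_\theta(G(s)-G(t))-\sigma_0f_\theta(s-t)\bigr|
   \le\xi\sigma_0\bigl(f_1(s)+f_1(t)\bigr)
 \quad\text{and}\quad
 \Pr[G(s)\ne0]\le C_1f_1(s).
\]
\end{lemma}
\begin{proof}
Let $\Delta=f_1(s)+f_1(t)$. We modify the cost $f_\theta(s-t)$ in three
steps, each with expected error at most $\xi\Delta/3$.

\emph{Wrapping the large values.} Let $H=\theta_+^{1/p}$, let
$\omega_0\le1/(8H)$ be small, and draw $\omega$ uniformly from
$[\omega_0,2\omega_0]$. Let $\bar s$ be the element of $s+\omega^{-1}\Z$ in
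$[-\frac1{2\omega},\frac1{2\omega})$. Then
$|\bar s|\le\min(|s|,\frac1{2\omega_0})$. Call $u$ \emph{large} if
$|u|\ge\frac1{4\omega_0}$. In that case $u\omega$ is uniform on an interval
of length at least $1/4$. So it falls within $2\omega_0H$ of a given point
of $\R/\Z$ with probability at most $20\omega_0H$.

If neither $s$ nor $t$ is large, then wrapping changes nothing. So let $s$
be large, which implies $\Delta\ge1$. If $|s-t|\le H$, then
$\bar s-\bar t=s-t$ unless $s\omega$ is within $2\omega_0H$ of
$\frac12+\Z$. If $|s-t|>H$, then the cost remains $\theta$ unless $s-t$ is
within less than $H$ of $\omega^{-1}\Z$. This requires that $s-t$ is large
and that $(s-t)\omega$ is within $2\omega_0H$ of $\Z$. In both cases the
expected error is at most $20\omega_0H\theta_+\Delta$, which is small
enough for small $\omega_0$. We now replace $s,t$ by $\bar s,\bar t$. This
does not increase $f_1(s)$ or $f_1(t)$.

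\emph{Magnifying the small values.} Choose a small $\iota\in(0,1)$, then
$h\in(0,\iota]$ with $(2h)^p\le\theta_-$, and then a large $Q\ge2$. Draw
$\upsilon$ uniformly from $[0,1]$, and let $h_j=hQ^{-j-\upsilon}$. Band $0$
is the set $\{|s|>h_0\}$, and band $j\ge1$ is $\{h_j<|s|\le h_{j-1}\}$. Put
$c_0=1$, and $c_j=Q^{j-1}$ for $j\ge1$. Let $G_j(s)=c_js$ if $s$ is in band
$j$, and $G_j(s)=0$ otherwise. Consider
\[
  T=\sum\nolimits_{j\ge0}c_j^{-p}f_\theta\bigl(G_j(s)-G_j(t)\bigr).
\]
For $j\ge1$ we have $|G_j|\le h$, so the cap is inactive there. Hence
$T=f_\theta(s-t)$ if $s,t$ are in the same band or one of them is zero.
Otherwise $T=f_\theta(s)+f_\theta(t)$.

Assume $|t|\le|s|$, so that $|t|\le h$ whenever the bands differ. If
$|t|\le\iota|s|$ and the bands differ, then
\[
 f_\theta(t)\le\iota^pf_1(s)
 \quad\text{and}\quad
 |f_\theta(s-t)-f_\theta(s)|\le\bigl((1+\iota)^p-1\bigr)\theta_+f_1(s).
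\]
This error is small for small $\iota$. If $|t|>\iota|s|$, then the bands
differ with probability at most $\ln(1/\iota)/\ln Q$, and the error is at
most $2^{p-1}\theta_+\Delta$. So the expected error is small for large $Q$.

\emph{Rounding.} A nonzero value $G_j(s)$ has absolute value at least
$h/Q^2$. Therefore
\begin{equation}\label{eq:support}
  \sum\nolimits_jc_j^{-p}\,\ind{G_j(s)\ne0}\le(Q^2/h)^pf_1(s).
\end{equation}
Round the values $G_j(\cdot)$ toward zero, to multiples of a small
$\delta$. They are bounded, so they now lie in a finite set $\Sigma$. Since
$f_\theta$ is Lipschitz, \eqref{eq:support} shows that $T$ changes by
$O(\delta\Delta)$.

Finally, let $\sigma_0=1/\sum_jc_j^{-p}$. Choose $j$ with probability
$\sigma_0c_j^{-p}$, and let $G(s)$ be the rounded value of $G_j(\bar s)$.
The bound on $\Pr[G(s)\neq0]$ follows from \eqref{eq:support}.
\end{proof}

\begin{lemma}\label{lem:embed}
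For all $C,\xi>0$ there are a finite set $\Sigma\subset\R$ and a constant
$\sigma>0$, independent of $k$ and $d$, and a random map
$\varphi:\R^d\to\Sigma$ computable in $O(d)$ time, with the following
property. If $F_1(x),F_1(y)\le Ck$ and $\theta\in\Theta$, then
\[
 \bigl|\E f_\theta(\varphi(x)-\varphi(y))-\sigma F_\theta(x-y)/k\bigr|
 \le\xi\sigma/2 .
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:coord} with error $\xi/(8C)$, and let
$\sigma\le\sigma_0$ be small. Independently for each $i\in[d]$, let $G^i$
be a copy of $G$ with probability $\sigma/(\sigma_0k)$, and the zero map
otherwise. Let $\varphi(x)$ be the first nonzero term of
$G^1(x_1),\ldots,G^d(x_d)$, or $0$ if there is none.

The sum $Z=\sum_if_\theta(G^i(x_i)-G^i(y_i))$ has expectation within
$\xi\sigma/4$ of $\sigma F_\theta(x-y)/k$. Let $\nu$ count the indices $i$
for which $G^i(x_i)$ or $G^i(y_i)$ is nonzero. If $\nu\le1$, then
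$Z=f_\theta(\varphi(x)-\varphi(y))$. So these two quantities always differ
by at most $\theta_+\nu(\nu-1)$. By independence,
$\E[\nu(\nu-1)]\le(\E\nu)^2\le(2CC_1\sigma/\sigma_0)^2$. For small
$\sigma$, this second error is at most $\xi\sigma/4$.
\end{proof}

\subsection{The preprocessing and query algorithms}

\paragraph{Input.}
We are given $P,k,r$, factors $\alpha'>\alpha$ and $\beta'>\beta$, a pair
$(\rho_q,\rho_u)\in\Reg_p(\alpha,\beta)$, and $\gamma\in(0,1/2]$. Choose
$\xi\in(0,1)$ so small that $\chi=(1+\xi)((1+\xi)^3+2\xi)$ satisfies
$\chi\alpha\le\alpha'$ and $\chi\beta^p\le\beta'^p$. Let $\Theta$ be a
finite geometric progression with ratio $1+\xi$, from
$\theta_-\le\xi/\alpha$ to $\theta_+\ge\beta^p/\xi$.

\paragraph{Preprocessing.}
Partition $P$ by Lemma~\ref{lem:local}. Draw $m=O(\log n)$ independent maps
$\varphi_1,\ldots,\varphi_m$ from Lemma~\ref{lem:embed}. In a cell with
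center $z$, represent $x$ by the string
$\hat x=(\varphi_1(x-z),\ldots,\varphi_m(x-z))$. For each cell, build the
structure of Theorem~\ref{thm:strings} with slack $\zeta=\xi\sigma$, and
with the following costs and thresholds, for $\theta\in\Theta$:
\[
 g_\theta(s,t)=f_\theta(s-t),\qquad
 a_\theta=\sigma(1+\xi)(1+\theta),\qquad
 b_\theta=\sigma(1+\xi)^3(\beta^p+\alpha\theta).
\]
Repeat the whole construction $O(n^\gamma\log(nd))$ times, independently.

\paragraph{Query.}
In each repetition, find the cell of $q$, and query its structure with
$\hat q$. If the point found is $(\alpha',\beta')$-acceptable, which takes
$O(d)$ time to check, report it.

\subsection{Analysis}

\begin{lemma}\label{lem:grid}
Let $F(\theta)$ be nondecreasing, with $F(\theta)/\theta$ nonincreasing.
Let $a,b>0$ satisfy $a/b\in\{1,\beta^p/\alpha\}$. If
$F(\theta)\le a+b\theta$ on $\Theta$, then
$F(\theta)\le(1+\xi)(a+b\theta)$ for all $\theta>0$.
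\end{lemma}
\begin{proof}
For $\theta_-\le\theta\le\theta_+$, round $\theta$ up to $\Theta$. For
$\theta<\theta_-$, we have $F(\theta)\le a+b\theta_-\le(1+\xi)a$. For
$\theta>\theta_+$, we have
$F(\theta)\le\theta(a/\theta_++b)\le(1+\xi)b\theta$.
\end{proof}

\begin{lemma}\label{lem:correct}
Every critical source admits $(\rho_q,\rho_u)$. If $P$ contains a point
near $q$, then each repetition finds an $(\alpha',\beta')$-acceptable point
with probability $\Omega(n^{-\gamma})$.
\end{lemma}
\begin{proof}
Let $\sigma'=\sigma(1+\xi)^2$. By Lemma~\ref{lem:grid}, a critical source
has $\E f_\theta(X-Y)\le\sigma'(1+\theta)$ for all $\theta>0$. It also has
$\E f_\theta(X'-Y)\ge b_\theta>\sigma'(\beta^p+\alpha\theta)$ for some
$\theta$. So it is $(\alpha,\beta)$-hard, which gives the first claim.

Let $x^*$ be near $q$, and condition on the event of
Lemma~\ref{lem:local}. By Lemma~\ref{lem:embed} and Hoeffding's inequality,
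with probability $1-o(1)$ we have
\[
  |g_\theta(\hat x,\hat q)-\sigma F_\theta(x-q)/k|\le\xi\sigma
\]
for all $x$ in the cell and all $\theta\in\Theta$. Then $\hat x^*$ is close
to $\hat q$, by \eqref{eq:near}. So with probability $1-o(1)$ a tolerable
string $\hat x$ is found. For $\theta\in\Theta$ it satisfies
$F_\theta(x-q)\le k((1+\xi)^3+2\xi)(\beta^p+\alpha\theta)$. By
Lemma~\ref{lem:grid}, $F_\theta(x-q)\le k\chi(\beta^p+\alpha\theta)$ for
all $\theta>0$. Now apply \eqref{eq:accept}.
\end{proof}

\subsection{The result}

One repetition takes $\tO(dn+n^{1+\rho_u+3\gamma})$ expected space and
preprocessing time, and $\tO(d+n^{\rho_q+3\gamma})$ expected query time.
Replacing $\gamma$ by $\gamma/4$ gives our main theorem.

\begin{theorem}\label{thm:main}
Fix $p\ge1$, $\alpha'>\alpha>1$, $\beta'>\beta>1$,
$(\rho_q,\rho_u)\in\Reg_p(\alpha,\beta)$ and $\gamma>0$. For any set $P$ of
$n$ points in $\R^d$, any integer $k\ge1$ and any $r>0$, there is a data
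structure with these guarantees.
\begin{enumerate}[label=(\Alph*)]
\item The expected space and preprocessing time are
$\tO(dn^{1+\rho_u+\gamma})$.
\item The expected time of any query is $\tO(dn^{\rho_q+\gamma})$.
\item If some $x^*\in P$ has $\tail{x^*-q}{k}\le r$, then with high
probability it reports a point $x\in P$ with
$\tail{x-q}{\lceil\alpha'k\rceil}\le\beta'r$.
\end{enumerate}
\end{theorem}

\section{A matching lower bound}

\subsection{The model}

Let $\Xi\subset\R$ be a fixed finite set, and let $d=\lceil\ln^2n\rceil$. A
\emph{tree scheme} first draws, without seeing the data, a family
$\mathcal B$ of at most $\exp(n^{o(1)})$ subsets of $\Xi^d$. Given
$P\subseteq\Xi^d$, it then builds a rooted tree by any method.
\begin{itemize}
\item Each node $v$ has a set $B_v\in\mathcal B$ of queries that
\emph{reach} it. The root is reached by all queries, and $B_v$ is contained
in the set of the parent of $v$.
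\item Each leaf other than the root may store one point of $P$. A query
\emph{succeeds} if it reaches a leaf with an acceptable point.
\item The \emph{size} is the number of nodes. The \emph{time} of a query is
the total number of children of the nodes it reaches.
\end{itemize}
In effect, the only restriction is that the tests along a path have a
description of $n^{o(1)}$ bits.

Our data structure is a tree scheme, with the stored samples as leaves.
Once the grids and the maps $\varphi_i$ are drawn, each $B_v$ is determined
by $\tO(1)$ data points, types and filters. A list-of-points structure
\cite{ALRW17} with polynomially many lists is also a tree scheme, up to a
logarithmic factor: place its lists at the bottom of a balanced binary
tree.

\subsection{Analysis}

Fix an $(\alpha,\beta)$-hard source, scaled so that $a=b=\sigma$ in
Definition~\ref{def:hard}. Let $\Xi$ be the set of values of $X$ and $Y$.
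Let $(w,x,y)$ consist of $d$ independent copies of $(W,X,Y)$. Given $w$,
write $\pi$ for the law of $(x,y)$, and $\mu,\nu$ for its marginals.

\begin{lemma}\label{lem:single}
Fix a value $w_0$ of $w$ and sets $A,B\subseteq\Xi^d$ with
$\pi_0=\pi(A\times B)>0$. There are a variable $U$ and a number $t>0$ such
that
\[
 I_X\ge t\ln\frac1{\mu(A)},\qquad
 I_{XY}-I_X\le t\ln\frac{e\mu(A)}{\pi_0},\qquad
 I_{XY}-I_Y\le t\ln\frac{e\nu(B)}{\pi_0}.
\]
\end{lemma}
\begin{proof}
Let $Z=\ind{w=w_0,\ x\in A,\ y\in B}$ and $t=\Pr[Z=1]/d$. Then
$I(Z;x,y\mid w)=H(Z\mid w)\le dt\ln(e/\pi_0)$. Given $Z=1$, the point $x$
lies in $A$, so its law has divergence at least $\ln(1/\mu(A))$ from $\mu$.
Hence $I(Z;x\mid w)\ge dt\ln(1/\mu(A))$. Likewise
$I(Z;y\mid w)\ge dt\ln(1/\nu(B))$.

Take a uniform $i\in[d]$, let $(W,X,Y)=(w_i,x_i,y_i)$, and let
$U=(i,Z,w_{\ne i},x_{<i},y_{<i})$. The coordinates are independent, so the
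chain rule gives $dI_{XY}=I(Z;x,y\mid w)$. Dropping $y_{<i}$ from $U$, it
gives $dI_X\ge I(Z;x\mid w)$. Symmetrically, $dI_Y\ge I(Z;y\mid w)$.
\end{proof}

The hard instance is as follows. Draw $w$, and draw the $n$ points of $P$
independently from $\mu$. Pick a uniform point $x^*$ of $P$, and draw $q$
from the law of $y$ given $x=x^*$. Let $k=\lceil(1+\xi)\sigma d\rceil$ and
$r=k^{1/p}$, for a small constant $\xi>0$.

\begin{lemma}\label{lem:instance}
With probability $1-o(1)$, the point $x^*$ is near $q$, no other point of
$P$ is $(\alpha,\beta)$-acceptable, and every atom of $\mu$ has mass at
most $1/n$.
\end{lemma}
\begin{proof}
Since $d=\omega(\log n)$, Chernoff's inequality shows the following with
probability $1-o(1)$. The type of $(x^*,q)$ is entrywise within a factor
$1\pm\xi$ of the law of $(X,Y)$. For all other $x\in P$, the type of
$(x,q)$ is similarly close to the law of $(X',Y)$. Then $x^*$ is near, by
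\eqref{eq:near}. For small $\xi$ and large $n$, the other points have
$F_\theta(x-q)>\beta^pk+\lceil\alpha k\rceil\theta$ at the $\theta$ that
witnesses hardness. By Lemma~\ref{lem:dual} they are not acceptable.

Finally, $X$ is not a function of $W$, since $X'=X$ contradicts hardness.
So the atoms of $\mu$ have mass $e^{-\Omega(d)}$ with probability $1-o(1)$.
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:lower}
Let $(\rho_q,\rho_u)\in[0,\infty)^2\setminus\Reg_p(\alpha,\beta)$. There
are a finite set $\Xi$ and parameters $k,r$, depending on $n$, for which no
tree scheme has all the following properties, for every $P$ and $q$:
expected size $n^{1+\rho_u+o(1)}$, expected time $n^{\rho_q+o(1)}$, and
probability at least $2/3$ of finding an $(\alpha,\beta)$-acceptable point
whenever a near point exists.
\end{theorem}
\begin{proof}
Take a hard source that does not admit $(\rho_q,\rho_u)$, and suppose that
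such a scheme exists for its instance. For $B\subseteq\Xi^d$, let
$s_B(x)=\Pr[y\in B\mid x,w]$. Let $s(B)$ be the largest $s$ with
$\mu\{s_B\ge s\}\ge1/n$. Call $x$ \emph{exceptional} for $B$ if
$s_B(x)>s(B)$. The exceptional points have $\mu$-measure less than $1/n$.
So $P$ contains $L$ of them with probability at most $1/L!$. For a suitable
$L=n^{o(1)}$, with probability $1-o(1)$, every $B\in\mathcal B$ has fewer
than $L$ exceptional points in $P$.

For $x\in P$, let $\phi(x)$ be the probability that $q$ reaches a leaf
storing $x$, given $w$, $P$, the tree, and $x^*=x$. By
Lemma~\ref{lem:instance}, the average of $\phi$ over $P$ has expectation at
least $2/3-o(1)$. So this average is at least $1/3$ with probability at
least $1/2-o(1)$. Apply Markov's inequality, with factor $5$, to the size
and to the average time of a query drawn from $\nu$. We can then fix $w$,
$P$ and the tree so that all of the following hold:
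\begin{itemize}
\item $\sum_{x\in P}\phi(x)\ge n/3$, and the atoms of $\mu$ are at most
$1/n$;
\item every $B\in\mathcal B$ has fewer than $L$ exceptional points in $P$;
\item the tree has at most $S=n^{1+\rho_u+o(1)}$ nodes;
\item $\sum_u\nu(B_{u^-})\le T=n^{\rho_q+o(1)}$, where $u$ ranges over the
non-root nodes and $u^-$ is the parent of $u$.
\end{itemize}

Consider a leaf storing $x$. Let $u$ be the first node on its path for
which $x$ is exceptional, or the leaf itself if there is none. \emph{Charge}
$x$ to $u$. No point is exceptional for the root, so $u$ has a parent, and
$x$ is not exceptional for it. Thus the query of $x$ reaches $u$ with
probability at most $s(B_{u^-})$. Each node is charged by at most $L$
points. The union bound gives
\[
  n/3\le L\sum\nolimits_us(B_{u^-}).
\]
Consequently, some $B=B_{u^-}$ satisfies
\[
  s(B)\ge\max\Bigl(\frac{n}{7LS},\ \frac{n\,\nu(B)}{7LT}\Bigr),
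\]
since otherwise $\sum_us(B_{u^-})\le2n/(7L)$.

Choose $A\subseteq\{s_B\ge s(B)\}$ with $1/n\le\mu(A)\le2/n$. Then
$\pi_0=\pi(A\times B)\ge s(B)\mu(A)$. Hence
\[
  \mu(A)/\pi_0\le7LS/n=n^{\rho_u+o(1)}
  \qquad\text{and}\qquad
  \nu(B)/\pi_0\le7LT=n^{\rho_q+o(1)}.
\]
For any $\gamma>0$ and large $n$, Lemma~\ref{lem:single} now gives
\eqref{eq:admit}. So the source admits $(\rho_q,\rho_u)$, a contradiction.
\end{proof}

\section{Evaluating the exponents}

Let $c=\min(\alpha,\beta^p)$. For $\lambda\in(0,1]$, let
\[
 \Gamma(\lambda)=\bigl\{(\rho_q,\rho_u)\in[0,\infty)^2:\
   \sqrt{\rho_q}+\lambda\sqrt{\rho_u}\ge\sqrt{1-\lambda^2}\bigr\}.
\]
This set grows with $\lambda$. It contains $(1-\lambda^2,0)$ and
$(0,\lambda^{-2}-1)$, and its smallest balanced exponent is
$\frac{1-\lambda}{1+\lambda}$. The set $\Gamma(1-1/c)$ is exactly
\eqref{eq:curve}.

\subsection{Hard sources are correlated}

The \emph{correlation} of a source is the maximum of
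$\E[u(X)v(Y)\mid W=w]$, over all classes $w$, and over all functions $u,v$
with mean zero and variance at most one in that class.

\begin{lemma}\label{lem:corr}
A source of correlation $\lambda>0$ admits every pair in $\Gamma(\lambda)$.
\end{lemma}
\begin{proof}
Let $w,u,v$ attain the maximum, so that both variances are one. Let
$a=\sqrt{\rho_q+\gamma/2}$, $b=\sqrt{\rho_u+\gamma/2}$ and
$Z=a\,u(X)+b\,v(Y)$. Let $U\in\{\pm1\}$ have conditional mean $tZ$ in class
$w$, and mean zero elsewhere. Take expectations within class $w$. As
$t\to0$, the quantities $I_{XY}$, $I_X$ and $I_Y$, divided by
$\Pr[W=w]t^2/2$, tend to $\E Z^2$, $\E(\E[Z\mid X])^2$ and
$\E(\E[Z\mid Y])^2$, respectively. We have
\begin{align*}
 \E(\E[Z\mid X])^2&\ge(\E[Z\,u(X)])^2=(a+\lambda b)^2>1-\lambda^2,\\
 \E Z^2-\E(\E[Z\mid X])^2&=b^2\,\E\operatorname{Var}(v(Y)\mid X)
   \le b^2(1-\lambda^2).
\end{align*}
Symmetrically, $\E Z^2-\E(\E[Z\mid Y])^2\le a^2(1-\lambda^2)$. So
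\eqref{eq:admit} holds for small $t$.
\end{proof}

\begin{lemma}\label{lem:hardcorr}
The correlation $\lambda$ of an $(\alpha,\beta)$-hard source satisfies:
\begin{enumerate}[label=(\roman*)]
\item $\lambda\ge1-1/c$, if $p=1$;
\item $\lambda\ge1-\frac{e}{(e-1)c}$, if $p\le2$;
\item $\lambda\ge1-O_p(c^{-1/p})$ and $\lambda=\Omega_p((1-1/c)^{p+2})$,
for every $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale the source so that hardness is witnessed at $\theta=1$. Then
$\mathcal N=\E f_1(X-Y)$ and $\mathcal F=\E f_1(X'-Y)$ satisfy
$\mathcal F>c\mathcal N$. For any map $h$ into a Hilbert space,
\begin{equation}\label{eq:hilbert}
 \E\|h(X)-h(Y)\|^2\ge(1-\lambda)\,\E\|h(X')-h(Y)\|^2 .
\end{equation}
Indeed, in each class the two expectations differ by twice the covariance
of $h(X)$ and $h(Y)$. This is at most $\lambda$ times the sum of their
variances, and that sum is at most $\E\|h(X')-h(Y)\|^2$.

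The function $D$ is a squared Hilbert distance, since it is the probability
that a random partition separates two points. For $p=1$ it equals
$f_1(s-t)$, which gives (i). For $p\le2$, the function $1-\exp(-|s-t|^p)$
is a squared Hilbert distance \cite{Sch38}. It lies between
$(1-1/e)f_1(s-t)$ and $f_1(s-t)$, which gives (ii).

For (iii), let $X''$ be another independent copy of $X$ given $W$. By
\eqref{eq:triangle}, $\E[f_1(X-X'')+f_1(Y-X'')]\le(2^p+1)\mathcal F$.
Translating each class by a suitable value of $X''$, we may assume that
\begin{equation}\label{eq:center}
  \E f_1(X)+\E f_1(Y)\le(2^p+1)\mathcal F .
\end{equation}
By \eqref{eq:mazur} and H\"older's inequality,
$\E D(X,Y)=O_p(\mathcal N^{1/p}\mathcal F^{1-1/p})$, while
$\E D(X',Y)\ge2^{1-p}\mathcal F$. The first bound follows from
\eqref{eq:hilbert}.

For the second bound, let $\eps=1-1/c$ and $L=\lceil2p/\eps\rceil$. Let
$[s]_u$ be an integer nearest to $Ls/u$, and define
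\[
  H(s,t)=\int_0^1pu^{p-1}\,\ind{\,|[s]_u-[t]_u|>L\,}\,du .
\]
The indicator is $0$ when $|s-t|<u$, and $1$ when $|s-t|>u(L+1)/L$. Hence
$(1-\eps/2)f_1(s-t)\le H(s,t)\le f_1(s-t)$, and so
\[
  \E H(X',Y)-\E H(X,Y)\ge\eps\mathcal F/2 .
\]
Fix a class and a value of $u$. The difference between the two expectations
of the indicator is
\[
 \sum_{|i-j|\le L}\operatorname{Cov}\bigl(\ind{[X]_u=i},\ind{[Y]_u=j}\bigr)
 \le\lambda(2L+1)\bigl(\Pr[[X]_u\ne0]+\Pr[[Y]_u\ne0]\bigr).
\]
Here we bounded each covariance by $\lambda/2$ times the sum of the two
variances, and used
$\sum_i\operatorname{Var}\ind{[X]_u=i}\le2\Pr[[X]_u\ne0]$. Moreover,
$\int_0^1pu^{p-1}\ind{[s]_u\ne0}\,du\le(2L)^pf_1(s)$. Integrating, and
using \eqref{eq:center}, we get
$\eps/2\le\lambda(2L+1)(2L)^p(2^p+1)$.
\end{proof}

\subsection{Two hard sources}

A \emph{cube source} with noise $\eta\in(0,1/2)$ has a single class. The
variable $X$ is an injective image of a uniform bit string. The variable
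$Y$ is the image of the same string, after each bit is flipped
independently with probability $\eta$.

\begin{lemma}\label{lem:cube}
Every pair admitted by a cube source with noise $\eta$ lies in
$\Gamma(1-2\eta)$.
\end{lemma}
\begin{proof}
Let $\lambda=1-2\eta$, $t>0$ and $s=\lambda^2/t$. Two-function
hypercontractivity \cite[Chapter 10]{OD14} states that
$\E[f(X)g(Y)]\le\|f\|_{1+s}\|g\|_{1+t}$. Fix a value of $U$. Let $f^{1+s}$
and $g^{1+t}$ be the conditional densities of $X$ and of $Y$ with respect
to their unconditional laws. Then $\E[fg]\le1$. By Jensen's inequality, the
conditional law of $(X,Y)$ has divergence at least $\E[\ln(fg)\mid U]$ from
the unconditional law. Averaging over $U$ gives
\[
  I_{XY}\ge\frac{I_X}{1+s}+\frac{I_Y}{1+t}.
\]
With $a=(I_{XY}-I_Y)/I_X$ and $b=(I_{XY}-I_X)/I_X$, this rearranges to
$(a+tb)(1+\lambda^2/t)\ge1-\lambda^2$. The infimum of the left side over
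$t>0$ is $(\sqrt a+\lambda\sqrt b)^2$.
\end{proof}

\begin{lemma}\label{lem:examples}
For every $p$ and every $\eta<1/(2c)$, some cube source with noise $\eta$
is $(\alpha,\beta)$-hard. If $p>1$ and $\alpha=\beta^p$, the same holds for
some $\eta>1/(2c)$. If moreover $p=2$, one can take
$\eta=(1.1-o(1))/(2c)$ as $c\to\infty$.
\end{lemma}
\begin{proof}
First use one bit, with values $0$ and $1$. For every $t\in(0,1)$, we have
$\E f_\theta(X-Y)=\eta\min(1,\theta)\le\eta(1-t)+\eta t\theta$. Also
$\E f_1(X'-Y)=1/2$. This exceeds $\eta((1-t)\beta^p+t\alpha)$ for a
suitable $t$, whenever $\eta<1/(2c)$.

For $p>1$, use two bits, and map $00,01,11,10$ to $0,\ t,\ 1,\ 1+t$,
respectively. Under $f_1$, flipping both bits costs $1$. Flipping one bit
costs, on average,
\[
  \varrho=\bigl(2t^p+(1-t)^p+1\bigr)/4 ,
\]
and $\varrho<1/2$ for small $t>0$. We get
$\mathcal N=\E f_1(X-Y)=2\eta(1-\eta)\varrho+\eta^2$ and
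$\mathcal F=\E f_1(X'-Y)=\varrho/2+1/4$.

In Definition~\ref{def:hard}, take
$a=\E\bigl[|X-Y|^p\,\ind{|X-Y|\le1}\bigr]$ and $b=\Pr[|X-Y|>1]$. The first
condition holds, and $a+b=\mathcal N$. So the source is hard if
$\mathcal F/\mathcal N>c$. Now
\[
 \frac{\mathcal F}{\mathcal N}
 =\frac1{2\eta}\cdot\frac{2\varrho+1}{4\varrho+2\eta(1-2\varrho)},
\]
and the second factor exceeds $1$ for all $\eta<1/2$. Thus
$\mathcal F/\mathcal N>c$ at $\eta=1/(2c)$, and also for slightly larger
$\eta$. For $p=2$ and $t=1/3$ we have $\varrho=5/12$, and the second factor
tends to $11/10$ as $\eta\to0$.
\end{proof}

\subsection{The result}

The four lemmas above give the following.

\begin{theorem}\label{thm:explicit}
Let $c=\min(\alpha,\beta^p)$.
\begin{enumerate}[label=(\Alph*)]
\item We have $\Reg_p(\alpha,\beta)\subseteq\Gamma(1-1/c)$, with equality
for $p=1$.
\item We have $\Reg_p(\alpha,\beta)\supseteq\Gamma(\lambda)$ for every
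positive lower bound $\lambda$ of Lemma~\ref{lem:hardcorr}.
\item If $p>1$ and $\alpha=\beta^p$, then
$\Reg_p(\alpha,\beta)\subseteq\Gamma(\lambda)$ for some $\lambda<1-1/c$.
For $p=2$ one can take $\lambda=1-(1.1-o(1))/c$ as $c\to\infty$.
\end{enumerate}
\end{theorem}

\begin{corollary}
In $L_1$, $(\alpha,\beta)$-approximate robust search achieves all exponents
satisfying \eqref{eq:curve} with $c=\min(\alpha,\beta)$. Tree schemes
achieve no others.
\end{corollary}
\begin{proof}
The curve depends continuously on $c$. So we can apply
Theorem~\ref{thm:main} with slightly smaller factors, and absorb the change
into $\gamma$. The second claim is Theorem~\ref{thm:lower}.
\end{proof}

\begin{corollary}\label{cor:eps}
Fix $p\ge1$ and $\eps\in(0,1)$. Then $(1+\eps,1+\eps)$-approximate robust
search in $L_p$ achieves the exponents
\[
 (\rho_q,\rho_u)=\bigl(1-\Omega_p(\eps^{2p+4}),\ 0\bigr)
 \qquad\text{and}\qquad
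 (\rho_q,\rho_u)=\bigl(0,\ O_p(\eps^{-2p-4})\bigr).
\]
So does ordinary $(1+\eps)$-ANN in $L_p$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} and Theorem~\ref{thm:explicit}(B) with
$\alpha=\beta=1+\eps/2$. For ordinary ANN, repeat each coordinate $t$
times, and take $k=1$. Discarding two coordinates now decreases the $p$th
power of any distance by a factor of at most $(1-2/t)^{-1}$. Take
$t=O(1/\eps)$, and adjust $\eps$ by a constant factor.
\end{proof}

\section{Conclusions}

For tree schemes, the cost of robust search is governed by a question about
a single coordinate. We solved that question exactly only for $p=1$. A
closed form for $\Reg_2$ is the most natural open problem. For $p>1$ we
also have not shown that $\Reg_p$ is continuous in $\alpha$ and $\beta$.
This would remove the arbitrarily small gap between Theorems~\ref{thm:main}
and~\ref{thm:lower}. The lower bound is for a restricted model, not for the
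cell-probe model. Finally, the sampling reduction of \cite{HM17} is far
simpler than our structure, and it would be useful to reach factors close
to $1$ by a comparably practical method.

\appendix

\section{When the radius is unknown}\label{app:radius}

The robust distance is not a metric, so the usual reduction from nearest to
near neighbors does not apply directly. The following reduction has no
dependence on the spread of the input.

Fix $\beta_0\in(\beta,\beta')$. Choose $\xi\in(0,1)$ so that
$\beta_1=\beta_0(1+\xi)+\xi$ satisfies $(1+\xi)\beta_1\le\beta'$. We use
Theorem~\ref{thm:main} with factors $(\alpha',\beta_0)$. By stopping a
query at ten times its expected time, and keeping $O(\log(nd))$ copies, we
may assume that its time bound holds in the worst case and that it fails
with probability $(nd)^{-\Omega(1)}$, with any desired constant. A
\emph{radius} is an integer power of $1+\xi$. Let
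$r^*=\min_{x\in P}\tail{x-q}{k}$.

\begin{lemma}\label{lem:allradii}
With $\tO(d)$ times the space and preprocessing, and $\tO(1)$ times the
query time, one can answer a query $(q,r)$ for any radius $r$. The answer
is either ``fail'' or a point with
$\tail{x-q}{\lceil\alpha'k\rceil}\le\beta_1r$. If $r\ge r^*$, it is a point
with high probability.
\end{lemma}
\begin{proof}
For $s>0$ and each coordinate, group the data points by joining consecutive
values that differ by at most $s$. Each group has one of its values as a
representative. As $s$ grows, merge the groups one pair at a time, keeping
the representative of the larger group. Let $x^s$ be the vector of
representatives of $x$. Then $\|x-x^s\|_p\le nds$, and $x^s$ changes at
most $d\log_2n$ times as $s$ grows.

Let $K=\max(nd/\xi,6\beta_0)$. Call $x$ \emph{stable} at $r$ if $x^s$ is
constant for $s\in[r/K,Kr]$. Each point is unstable at only $\tO(d)$ radii.
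For every radius, build a structure on the points that are unstable at it.

The stable radii of $x$ form $\tO(d)$ intervals. On each of them,
$\bar x=x^{Kr}=x^{r/K}$ is a fixed vector, and
$\|x-\bar x\|_p\le\xi r$. Store these intervals in a segment tree. Each
interval is stored in $\tO(1)$ nodes, and each radius lies in the range of
$\tO(1)$ nodes. Consider the vectors $\bar x$ of one node, and any $r$ in
its range. In each coordinate, their distinct values differ by more than
$Kr$. Replace the $j$th smallest value by $jK$, and build a single
structure with distance threshold $1+\xi$ on the resulting vectors.

To query this node, replace $q_i$ by $jK+(q_i-v)/r$ if $q_i$ is within
$Kr/3$ of the $j$th value $v$. If there is no such value, replace it by
$-K$. Every difference $|\bar x_i-q_i|/r$ that is at most $K/3$ is
preserved, and all the others remain above $K/3$. Since
$K/3\ge\beta_0(1+\xi)$, this changes neither nearness nor acceptability.

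The function $\tail{\cdot}{j}$ is $1$-Lipschitz in $L_p$. So a stable point
with $\tail{x-q}{k}\le r$ has $\tail{\bar x-q}{k}\le(1+\xi)r$, and the
point returned by its node has
$\tail{x-q}{\lceil\alpha'k\rceil}\le\beta_1r$. We query the structure of
the unstable points and all the relevant nodes, and check their answers
directly.
\end{proof}

\begin{theorem}
Under the hypotheses of Theorem~\ref{thm:main}, but with no radius given,
one can report with high probability a point $x\in P$ with
$\tail{x-q}{\lceil\alpha'k\rceil}\le\beta'r^*$. The expected space and
preprocessing time are $\tO(d^2n^{1+\rho_u+\gamma})$, and the expected
query time is $\tO(dn^{\rho_q+\gamma})$.
\end{theorem}
\begin{proof}
Let $\mathcal D$ be the set of positive numbers $|x_i-q_i|$, for $x\in P$
and $i\in[d]$. If it is empty, any point is correct. Either $r^*=0$, or
$r^*\in[\delta,d\delta]$ for some $\delta\in\mathcal D$, namely the
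$(k+1)$th largest difference of an optimal point.

First query Lemma~\ref{lem:allradii} with the largest radius below
$\min\mathcal D/\beta_1$. A point returned has robust distance zero, and we
are done. Otherwise $r^*\ge\min\mathcal D$.

For $\delta\in\mathcal D$, let $\delta^+$ be the smallest radius that is at
least $d\delta$. The query $(q,\delta^+)$ succeeds for
$\delta=\max\mathcal D$. By binary search, find a $\delta$ for which it
succeeds, such that $\delta$ is the minimum of $\mathcal D$ or the query
fails for its predecessor. The set $\mathcal D$ is given implicitly by $2d$
sorted lists, so the search can use random pivots, each found in $\tO(d)$
time. It takes $O(\log(nd))$ rounds in expectation.

Failure at the predecessor $\delta_0$ implies $r^*>d\delta_0$, and hence
$r^*\ge\delta$. So $r^*\ge\delta$ in either case. Now query all the
$O(1+\log d)$ radii in $[\delta,\delta^+]$, and report the best point
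found. If $r^*\le\delta^+$, one of these radii lies in $[r^*,(1+\xi)r^*]$.
Otherwise the point found at $\delta^+$ is already good enough. Only
$\tO(nd)$ radii, determined by $P$ and $q$, can ever be queried, so a union
bound completes the proof.
\end{proof}

\end{document}
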